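\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\NP}{NP}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}

\begin{document}

\title[Unimodular covers of cones, zonotopes and Minkowski sums]{Unimodular covers of simplicial cones, doubled zonotopes and Minkowski sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Unimodular cover, simplicial cone, fundamental parallelepiped, lattice zonotope, Minkowski sum, Newton polyhedron}
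\subjclass[2020]{52B20, 14M25, 13B22}

\begin{abstract}
A question going back to Seb\H{o} asks whether every rational simplicial cone is covered by unimodular cones whose generators lie in its fundamental parallelepiped. We prove that twice this parallelepiped suffices in every dimension. We deduce that: (a) $kZ$ has a unimodular cover for every lattice zonotope $Z$ and every integer $k \ge 2$; and (b) a Minkowski sum $k_1P_1+\dots+k_sP_s$ of dilated lattice polytopes has a unimodular cover whenever $k_i \ge 2\dim P_i$ for all $i$, whatever the ambient dimension. The case of dilation factor one remains open.
\end{abstract}

\maketitle

\section{Introduction} \label{sec.intro}

The subject of this paper is the size of the lattice vectors needed to cover a cone or a polytope by unimodular pieces. Such covers are a basic tool for affine semigroups, toric varieties and integer programs (cf. \cite{BG2009, Seb1990}). A unimodular cover of a lattice polytope shows that the polytope is normal. It also shows that every lattice point in the cone over the polytope is a nonnegative integer combination of linearly independent lattice points of degree one.

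A cone in $\RR^d$ is \emph{unimodular} if it is generated by a basis of $\ZZ^d$. A lattice simplex is \emph{unimodular} if its edge vectors at a vertex form such a basis. A \emph{unimodular cover} of a cone, or of a polytope, is a presentation of it as a finite union of unimodular cones, or of unimodular simplices. To linearly independent vectors $u_1, \dots, u_d \in \ZZ^d$ we associate the simplicial cone and the parallelepiped
$$C = \sum_{i=1}^d \RR_{\ge 0}\, u_i \qquad \text{and} \qquad \Pi = \sum_{i=1}^d [0,u_i].$$

The Hilbert basis of $C$ is contained in $\Pi$. Seb\H{o} \cite{Seb1990} proved that, in dimension at most three, every pointed rational cone has a unimodular triangulation by Hilbert basis elements. He conjectured that a unimodular cover by such elements exists in all dimensions. Bruns and Gubeladze \cite{BG1999} disproved this conjecture in dimension six. The following weaker statements are undecided.

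\begin{question} \label{quest.main} \mbox{}
\begin{enumerate}
\item Does $C$ always have a unimodular cover whose generators lie in $\Pi$?
\item Does $\Pi$ always have a unimodular cover?
\end{enumerate}
\end{question}

Part (1) is a variant of a question of Seb\H{o} \cite[p.~453]{Seb1990}, and it was also posed by Henk and Weismantel; see \cite[Section 1]{OW2026}. Part (2) is due to Codenotti and Santos \cite[Question 1.5]{CS2023}, who answered it affirmatively in dimension three. A positive answer to (2) would extend to all lattice zonotopes, since these are tiled by lattice parallelepipeds \cite{She1974}.

In arbitrary dimension, positive results have been obtained after a dilation. Bruns and Gubeladze \cite{BG2002} proved that $kP$ has a unimodular cover for every lattice $d$-polytope $P$ once $k$ exceeds a bound depending only on $d$, and they proved a similar statement for cones. Von Thaden \cite{vT2007} made these bounds polynomial in $d$. Very recently, Oertel and Wengiel \cite[Theorem 1.1 and Lemma 3.1]{OW2026} showed that $k \ge 2d$ suffices, and that $C$ has a unimodular cover with generators in $(2d-1)\conv(0,u_1,\dots,u_d)$. Their results give the two parts of Question \ref{quest.main} with $\Pi$ replaced by $(2d-1)\Pi$ and $2d\,\Pi$, respectively.

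We show that $2\Pi$ suffices in both parts. Our first main result concerns cones.

\medskip

\noindent\textbf{Theorem \ref{thm.cone}.} Let $u_1, \dots, u_d \in \ZZ^d$ be linearly independent. Then $\cone(u_1, \dots, u_d)$ has a unimodular cover in which every generator has the form
$$t_1u_1 + \dots + t_du_d \quad \text{with} \quad 0 \le t_i < 2 \ \text{ for all } i.$$

\medskip

For general polytopes the dilation factor must be at least $d-1$ (see \cite[Lemma 2.1]{OW2026}). Our second main result shows that, for zonotopes, every integer factor other than one works in every dimension.

\medskip

\noindent\textbf{Theorem \ref{thm.zonotope}.} Let $Z = a + \sum_{i=1}^n [0,k_iu_i]$ be a $d$-dimensional zonotope, where $a, u_i \in \ZZ^d$ and the $k_i \ge 2$ are integers. Then $Z$ has a unimodular cover.

\medskip

Theorem \ref{thm.zonotope} leads to a bound for Minkowski sums in which the ambient dimension is replaced by the dimensions of the summands. With a single summand, it is the bound $2d$ of \cite{OW2026}.

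\medskip

\noindent\textbf{Theorem \ref{thm.Minkowski}.} Let $P_1, \dots, P_s \subseteq \RR^d$ be lattice polytopes whose sum has dimension $d$, and let $k_i \ge 2\dim P_i$ be integers. Then $k_1P_1 + \dots + k_sP_s$ has a unimodular cover.

\medskip

These results fall short of Question \ref{quest.main} by a factor of two: we neither prove nor disprove the statements for $\Pi$ itself. Nor do we improve the bound $2d$ for an arbitrary lattice $d$-polytope.

As in \cite{OW2026}, our proof forgets a largest coordinate of the point to be covered, applies induction, and lifts the resulting basis. Projection and lifting appear already in \cite[Lemma 5.1]{BG2002}. In \cite{OW2026} the lifted basis is corrected by adding generators to one another, in a way that controls the sum of their coordinates. To control each coordinate separately, we confine all such additions to a single plane. This is possible because we can keep the coefficients of all generators but one, apart from unit vectors, small.

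The paper is organized as follows. Section \ref{sec.prel} fixes notation and records three elementary lemmas. In Section \ref{sec.plane} we prove the statement on plane lattices that drives the induction, Proposition \ref{prop.plane}.

Theorem \ref{thm.cone} is proved in Section \ref{sec.cone}. There we introduce admissible representations of a point, and we show in Proposition \ref{prop.admissible} that they can be built one coordinate at a time.

In Section \ref{sec.zonotope} we turn an admissible representation into a unimodular simplex, which gives Theorem \ref{thm.zonotope}. Finally, Section \ref{sec.Minkowski} contains the proof of Theorem \ref{thm.Minkowski} and an application to products of monomial ideals.

\section{Preliminaries} \label{sec.prel}

This section sets up the notation and the elementary tools used later. For background on lattice polytopes and cones, see \cite{BG2009}.

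We write $e_1, \dots, e_d$ for the unit vectors of $\RR^d$, and we set
$$B_d = [0,2)^d.$$
A \emph{lattice} in $\RR^d$ is a discrete subgroup of rank $d$. Unimodular cones and simplices with respect to a lattice $\Lambda$ are defined as in the introduction,with $\Lambda$ in place of $\ZZ^d$.

\begin{remark} \label{rmk.coordinates}
Let $u_1, \dots, u_d \in \ZZ^d$ be linearly independent. The linear map $u_i \mapsto e_i$ carries $\ZZ^d$ onto a lattice $\Lambda \supseteq \ZZ^d$, the cone $C$ onto $\RR^d_{\ge 0}$, and $\Pi$ onto $[0,1]^d$. We shall work in these coordinates.

Such a lattice $\Lambda$ is contained in $\frac1q\ZZ^d$ for some positive integer $q$. Hence its projection $\Lambda_k$ to the first $k$ coordinates is a lattice in $\RR^k$ containing $\ZZ^k$. Since $e_{k+1} \in \Lambda_{k+1}$, every point of $\Lambda_k$ lifts to a point of $\Lambda_{k+1}$ with last coordinate in $[0,1)$.
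\end{remark}

A bounded set contains finitely many lattice points. Thus, to obtain a finite cover, it is enough to place each point in a unimodular cone or simplex whose generators or vertices lie in a fixed bounded set.

The first lemma is classical.

\begin{lemma} \label{lem.triangle}
Let $L$ be a lattice in $\RR^2$, let $p,q \in L$ be linearly independent, and let $y \in \cone(p,q)$. Then $L$ has a basis $a,b \in \conv(0,p,q)$ with $y \in \cone(a,b)$.
\end{lemma}

\begin{proof}
Among the linearly independent pairs $a,b \in L \cap \conv(0,p,q)$ with $y \in \cone(a,b)$, choose one with $|\det(a,b)|$ minimal. Suppose that it is not a basis. By Pick's theorem, $\conv(0,a,b)$ contains a point $w = \alpha a + \beta b$ of $L$ other than its vertices, and $0 \le \alpha, \beta < 1$. One of the pairs $(a,w)$ and $(w,b)$ is linearly independent and generates a cone containing $y$. Its determinant is smaller in absolute value, a contradiction.
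\end{proof}

The second lemma is the usual greedy argument for complete sequences (cf. \cite{Bro1961}).

\begin{lemma} \label{lem.greedy}
Let $R, \mu_1, \dots, \mu_s$ be nonnegative real numbers such that $\mu_i \le R + \sum_{j>i} \mu_j$ for all $i$. If $0 \le E \le R + \sum_{i=1}^s \mu_i$, then there is a subset $I \subseteq \{1, \dots, s\}$ with
$$0 \le E - \sum_{i \in I} \mu_i \le R.$$
\end{lemma}

\begin{proof}
We use induction on $s$, the case $s = 0$ being clear. If $E \ge \mu_1$, put $1$ in $I$ and apply the induction hypothesis to $E - \mu_1$ and $\mu_2, \dots, \mu_s$. Otherwise $E < \mu_1 \le R + \sum_{j>1}\mu_j$, and the induction hypothesis applies to $E$ and $\mu_2, \dots, \mu_s$.
\end{proof}

The third lemma uses the staircase triangulation of a prism. A similar step occurs in the proof of \cite[Lemma 4.1]{OW2026}.

\begin{lemma} \label{lem.prism}
Let $\Lambda \supseteq \ZZ^d$ be a lattice, let $x \in [0,1]^d$, and let $J \subseteq \{1, \dots, d\}$. Let $p_0, \dots, p_r \in \Lambda \cap B_d$ be such that the vectors $p_i - p_0$, for $1 \le i \le r$, and $e_j$, for $j \in J$, form a basis of $\Lambda$. Suppose that
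$$x \in \conv(p_0, \dots, p_r) + \cone(e_j \mid j \in J).$$
Then $x$ lies in a $\Lambda$-unimodular simplex with vertices in $B_d$.
\end{lemma}

\begin{proof}
We use induction on $|J|$. There is nothing to prove if $J = \emptyset$, so let $j \in J$. Subtracting $e_j$ from each $p_i$ whose $j$-th coordinate is at least $1$ preserves the hypotheses. We may therefore assume that all these coordinates lie in $[0,1)$.

Write $x = \sum_i \theta_ip_i + \sum_{l \in J} \nu_le_l$ with $\theta_i, \nu_l \ge 0$ and $\sum_i \theta_i = 1$. Then $0 \le \nu_j \le x_j \le 1$. Thus $\nu_j = \sum_{i<h}\theta_i + \theta$ for some index $h$ and some $\theta \in [0,\theta_h]$. We get
$$\sum_i \theta_ip_i + \nu_je_j = \sum_{i<h}\theta_i(p_i+e_j) + \theta(p_h+e_j) + (\theta_h-\theta)p_h + \sum_{i>h}\theta_ip_i.$$
This is a convex combination of the $r+2$ points $p_0+e_j, \dots, p_h+e_j, p_h, \dots, p_r$ of $\Lambda \cap B_d$. Their differences generate the same group as $e_j$ and the $p_i - p_0$. The induction hypothesis now applies to these points and $J \setminus \{j\}$.
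\end{proof}

\section{Bases of plane lattices in a square} \label{sec.plane}

In this section, we express a point of the plane in a lattice basis contained in $B_2$. We arrange that one of the two basis vectors either has a small coefficient or is $e_2$. The other may have a large coefficient, but only if correspondingly many of its multiples stay in $B_2$.

\begin{proposition} \label{prop.plane}
Let $L$ be a lattice in $\RR^2$ containing $e_2$ and a point $(a,0)$ with $0 < a < 2$. Let $R \ge 0$ and $y \in [0,R]^2$. Then there are a basis $c,v$ of $L$, an integer $n \ge 2$, and real numbers $\mu, \lambda \ge 0$ such that
$$y = \mu c + \lambda v, \qquad c \in B_2, \qquad (n-1)v \in B_2,$$
and at least one of the following holds:
\begin{enumerate}
\item[(i)] $2\mu \le R$ and $2\lambda \le n(R-\mu)$;
\item[(ii)] $c = e_2$ and $2\lambda \le nR$.
\end{enumerate}
\end{proposition}

\begin{proof}
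By Lemma \ref{lem.triangle}, $L$ has a basis $c,v \in B_2$ with $y \in \cone(c,v)$. Choose one for which this cone is minimal under inclusion. Then $c+v \notin B_2$, since otherwise one of the bases $(c,c+v)$ and $(c+v,v)$ would give a smaller cone containing $y$.

Name the two vectors so that $y = \mu c + \lambda v$ with $0 \le \mu \le \lambda$. Let $n \ge 2$ be the least positive integer with $nv \notin B_2$. One of the two coordinate functions, say $f$, satisfies $f(c+v) \ge 2$. Let $g$ be the other one. From $y = \mu(c+v) + (\lambda-\mu)v$ we obtain
\begin{equation} \label{eq.f}
R \ge f(y) \ge 2\mu + (\lambda-\mu)f(v).
\end{equation}
In particular, $2\mu \le R$. If $f(nv) \ge 2$, then (\ref{eq.f}) gives
$$R \ge 2\mu + \frac{2(\lambda-\mu)}{n} \ge \mu + \frac{2\lambda}{n},$$
and (i) holds. Otherwise $g(nv) \ge 2$. If, in addition, $g(c) \ge 1$, then $R \ge g(y) \ge \mu + 2\lambda/n$, and (i) holds again. It remains to treat the situation where
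\begin{equation} \label{eq.remaining}
f(c+v) \ge 2, \qquad f(v) < \frac2n, \qquad g(v) \ge \frac2n, \qquad g(c) < 1.
\end{equation}
These inequalities imply that
\begin{equation} \label{eq.ratio}
f(c) > (n-1)f(v).
\end{equation}
Write $e_2 = Ac + Bv$ with $A,B \in \ZZ$, and set $j = |A|$ and $i = |B|$.

\smallskip

\emph{Case 1: $f$ is the first coordinate.} Then $Af(c) + Bf(v) = 0$. Both $f(c)$ and $f(v)$ are positive, because each is less than $2$ and their sum is at least $2$. Hence $j \ge 1$. By (\ref{eq.ratio}) we have $i > (n-1)j$, that is, $i \ge (n-1)j+1$. Therefore,
$$1 = g(e_2) \ge i\,g(v) - j\,g(c) > \frac{2\big((n-1)j+1\big)}{n} - j = \Big(1 - \frac2n\Big)j + \frac2n \ge 1.$$
This is a contradiction, so this case does not occur.

\smallskip

\emph{Case 2: $g$ is the first coordinate.} Then $Ag(c) + Bg(v) = 0$ with $g(v) > 0$. Hence $j \ge 1$, $AB \le 0$, and $i = jg(c)/g(v) < nj/2$. We also have
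$$1 = f(e_2) \ge jf(c) - if(v) \ge 2j - (i+j)f(v) > 2j - \frac{2(i+j)}{n}.$$
Since $i,j,n$ are integers, the two strict inequalities give
\begin{equation} \label{eq.integers}
2i \le nj-1 \qquad \text{and} \qquad n(2j-1) \le 2i+2j-1.
\end{equation}
If $n = 2$, the first inequality says that $i \le j-1$ and the second that $i \ge j$. Thus $n \ge 3$. Adding the inequalities in (\ref{eq.integers}) yields $(n-2)(j-1) \le 0$, and so $j = 1$.

It follows that $e_2 = \pm(c - iv)$. As $i < n/2 \le n-1$, inequality (\ref{eq.ratio}) shows that $f(c-iv) > 0$. Hence $c = e_2 + iv$. Thus $e_2, v$ is a basis of $L$, and
$$y = \mu e_2 + (\lambda + i\mu)v.$$
Finally, $R \ge g(y) \ge 2(\lambda+i\mu)/n$. This expression for $y$ satisfies (ii).
\end{proof}

\section{Unimodular covers of simplicial cones} \label{sec.cone}

In this section, we prove our first main result. Throughout, $\Lambda \supseteq \ZZ^d$ is a lattice and $x \in \RR^d$ is a point with
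$$0 \le x_1 \le x_2 \le \dots \le x_d.$$
The lattices $\Lambda_k$ are as in Remark \ref{rmk.coordinates}. We begin with the data that will be carried through the induction.

\begin{definition} \label{def.admissible}
An \emph{admissible representation of level $k$} consists of an integer $m \ge 2$ and an expression
\begin{equation} \label{eq.rep}
(x_1, \dots, x_k) = \sum_{i=1}^s \mu_iw_i + \lambda v + \sum_{j \in J} \nu_je_j
\end{equation}
with nonnegative coefficients, where $J \subseteq \{1, \dots, k\}$. Setting $R = x_k - \sum_{i=1}^s \mu_i$, we require that:
\begin{enumerate}
\item[(a)] the vectors $w_1, \dots, w_s$, $v$ and $e_j$, for $j \in J$, form a basis of $\Lambda_k$;
\item[(b)] the vectors $w_1, \dots, w_s$ and $(m-1)v$ lie in $B_k$;
\item[(c)] $\mu_i \le R + \sum_{l>i}\mu_l$ for all $i$;
\item[(d)] $2\lambda \le mR$.
\end{enumerate}
\end{definition}

By (d) we have $R \ge 0$, so the coefficients of the $w_i$ add up to at most $x_k$. Condition (c) will allow us to apply Lemma \ref{lem.greedy}.

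\begin{proposition} \label{prop.admissible}
An admissible representation of level $k$ exists for every $1 \le k \le d$.
\end{proposition}

\begin{proof}
For $k = 1$, write $\Lambda_1 = \frac1q\ZZ$ with $q$ a positive integer. Take $s = 0$, $J = \emptyset$, $v = 1/q$, $\lambda = qx_1$ and $m = 2q$.

Now let $k < d$, and let (\ref{eq.rep}) be admissible. Set
$$\widetilde R = x_{k+1} - \sum_{i=1}^s \mu_i.$$
Since $\widetilde R \ge R$, conditions (c) and (d) remain true with $\widetilde R$ in place of $R$.

\smallskip

\emph{Step 1: the plane above $v$.} Consider the rank two group
$$M = \{(hv,t) \in \Lambda_{k+1} \mid h \in \ZZ,\ t \in \RR\},$$
which contains $e_{k+1}$. Define
$$\sigma = \min\{t/h \mid (hv,t) \in M,\ 1 \le h \le m-1,\ t \ge 0\}.$$
The minimum is attained because $M$ is discrete. The vector $(m-1)v$ has a lift with last coordinate in $[0,1)$, so $0 \le \sigma < 1/(m-1) \le 2/m$. By (d),
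\begin{equation} \label{eq.sigma}
\sigma\lambda \le \widetilde R.
\end{equation}

Let $T$ be the linear isomorphism from the real span of $M$ to $\RR^2$ given by
$$T(hv,t) = \Big(\frac{2h}{m},\ t - \sigma h\Big),$$
and let $L = T(M)$. Then $L$ contains $T(e_{k+1}) = (0,1)$. It also contains a point $(a,0)$ with $0 < a < 2$, namely the image of a point at which $\sigma$ is attained.

We claim that
\begin{equation} \label{eq.box}
z \in M \ \text{ and } \ T(z) \in B_2 \quad \Longrightarrow \quad z \in B_{k+1}.
\end{equation}
Indeed, let $z = (hv,t)$. Then $0 \le h \le m-1$, so $hv \in B_k$ by (b). Moreover, $t \ge \sigma h \ge 0$. Suppose that $t \ge 2$. Then $z - 2e_{k+1}$ is a point of $M$ with nonnegative last coordinate. Hence $t - 2 \ge \sigma h$; this follows from the definition of $\sigma$ if $h \ge 1$, and it is trivial if $h = 0$. This contradicts $t - \sigma h < 2$, and (\ref{eq.box}) is proved.

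\smallskip

\emph{Step 2: lifting the $w_i$.} Choose $\alpha_i \in [0,1)$ with $(w_i,\alpha_i) \in \Lambda_{k+1}$, and put
$$E = x_{k+1} - \sum_{i=1}^s \mu_i\alpha_i - \sigma\lambda.$$
By (\ref{eq.sigma}), we have $0 \le \widetilde R - \sigma\lambda \le E \le x_{k+1} = \widetilde R + \sum_i \mu_i$. Condition (c) and Lemma \ref{lem.greedy} provide a set $I$ such that
$$\rho := E - \sum_{i \in I}\mu_i \in [0,\widetilde R].$$
Let $w_i' = (w_i,\alpha_i+1)$ for $i \in I$, and let $w_i' = (w_i,\alpha_i)$ for $i \notin I$. These vectors lie in $\Lambda_{k+1} \cap B_{k+1}$. Regarding the $e_j$ as unit vectors of $\RR^{k+1}$, we have
\begin{equation} \label{eq.lifted}
(x_1, \dots, x_{k+1}) = \sum_{i=1}^s \mu_iw_i' + y + \sum_{j \in J}\nu_je_j, \qquad \text{where } y = (\lambda v,\ \rho+\sigma\lambda).
\end{equation}

\smallskip

\emph{Step 3: decomposing $y$.} By (d), the point $T(y) = (2\lambda/m, \rho)$ lies in $[0,\widetilde R]^2$. Apply Proposition \ref{prop.plane} to $L$, $\widetilde R$ and $T(y)$, and pull the result back by $T$. We obtain a basis $c, v'$ of $M$, an integer $m' \ge 2$, and an expression $y = \mu c + \lambda'v'$ with $\mu, \lambda' \ge 0$. By (\ref{eq.box}), the vectors $c$ and $(m'-1)v'$ lie in $B_{k+1}$. Substitute this expression into (\ref{eq.lifted}).

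The projection induces an isomorphism $\Lambda_{k+1}/M \cong \Lambda_k/\ZZ v$. By (a), the classes of the $w_i'$ and of the $e_j$, for $j \in J$, form a basis of this group. Together with $c$ and $v'$, these vectors therefore form a basis of $\Lambda_{k+1}$.

Suppose that alternative (i) of Proposition \ref{prop.plane} holds. Set $w_{s+1}' = c$ and $\mu_{s+1} = \mu$, and keep $J$. The new value of $R$ is $R' = \widetilde R - \mu$. For $i \le s$ we have
$$R' + \sum_{l=i+1}^{s+1}\mu_l = \widetilde R + \sum_{l=i+1}^{s}\mu_l \ge \mu_i.$$
The two inequalities in (i) say that $\mu_{s+1} \le R'$ and $2\lambda' \le m'R'$. Thus (c) and (d) hold.

Suppose instead that alternative (ii) holds, so that $c = e_{k+1}$. Add $k+1$ to $J$ and set $\nu_{k+1} = \mu$. The new value of $R$ is $\widetilde R$, so (c) holds, and (d) is the inequality in (ii).

In both cases we have an admissible representation of level $k+1$.
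\end{proof}

\begin{theorem} \label{thm.cone}
Let $u_1, \dots, u_d \in \ZZ^d$ be linearly independent. Then $\cone(u_1, \dots, u_d)$ has a unimodular cover in which every generator has the form
$$t_1u_1 + \dots + t_du_d \quad \text{with} \quad 0 \le t_i < 2 \ \text{ for all } i.$$
\end{theorem}

\begin{proof}
By Remark \ref{rmk.coordinates}, it suffices to show that each $x \in \RR^d_{\ge 0}$ is a nonnegative combination of a basis of $\Lambda$ contained in $B_d$. After permuting the coordinates, we may assume that $x_1 \le \dots \le x_d$. An admissible representation of level $d$ is such a combination; note that $v \in B_d$ because $(m-1)v \in B_d$ and $m \ge 2$.
\end{proof}

The following example traces the construction.

\begin{example} \label{ex.run}
Let $\Lambda = \ZZ^3 + \ZZ\cdot\frac15(1,2,4)$ and $x = (5,6,6)$. At level $1$ we have $v = \frac15$, $\lambda = 25$ and $m = 10$. An admissible representation of level $2$ is
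$$(5,6) = 1\cdot\tfrac15(7,9) + 3\cdot\tfrac15(6,7),$$
with $w_1 = \frac15(7,9)$, $v = \frac15(6,7)$, $m = 2$ and $R = 5$.

In passing to level $3$, we find $\alpha_1 = \frac35$, $\sigma = \frac45$ and $E = 3$. Taking $I = \{1\}$ gives $\rho = 2$. Here $L = \ZZ^2$, and $T(y) = (3,2) = (1,0) + 2\cdot(1,1)$. The result is
$$(5,6,6) = \tfrac15(7,9,8) + \tfrac15(6,7,4) + 2\cdot\tfrac15(6,7,9).$$
The three vectors lie in $B_3$ and have determinant $-\frac15$, so they form a basis of $\Lambda$.
\end{example}

\section{Unimodular covers of zonotopes} \label{sec.zonotope}

In this section, we pass from cones to polytopes. The bounds on the coefficients of an admissible representation allow us to do so without any further dilation.

\begin{proposition} \label{prop.cube}
Let $\Lambda \supseteq \ZZ^d$ be a lattice. Every point $x \in [0,1]^d$ lies in a $\Lambda$-unimodular simplex with vertices in $B_d$.
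\end{proposition}

\begin{proof}
We may assume that $x_1 \le \dots \le x_d$. Take an admissible representation (\ref{eq.rep}) of level $d$, and set $S = 1 - \sum_i \mu_i$. Since $x_d \le 1$, we have $S \ge R \ge 0$. By (d),
$$0 \le \lambda \le \frac m2 S \le (m-1)S.$$
Choose an integer $0 \le h \le m-2$ with $hS \le \lambda \le (h+1)S$. The numbers $\theta = (h+1)S - \lambda$ and $\theta' = \lambda - hS$ are nonnegative, and they satisfy $\theta + \theta' = S$ and $h\theta + (h+1)\theta' = \lambda$. Hence
$$x = \Big(\sum_{i=1}^s \mu_iw_i + \theta\, hv + \theta'(h+1)v\Big) + \sum_{j \in J}\nu_je_j.$$
The expression in parentheses is a convex combination of the points $hv, (h+1)v, w_1, \dots, w_s$, all of which lie in $\Lambda \cap B_d$ by (b). By (a), the differences $v, w_1 - hv, \dots, w_s - hv$ and the vectors $e_j$, for $j \in J$, form a basis of $\Lambda$. The assertion now follows from Lemma \ref{lem.prism}.
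\end{proof}

Our second main result follows by the standard reduction of zonotopes to parallelepipeds (cf. \cite{She1974}).

\begin{theorem} \label{thm.zonotope}
Let $Z = a + \sum_{i=1}^n [0,k_iu_i]$ be a $d$-dimensional zonotope, where $a, u_i \in \ZZ^d$ and the $k_i \ge 2$ are integers. Then $Z$ has a unimodular cover.
\end{theorem}

\begin{proof}
Let $z \in Z$, and let $t$ be a vertex of the polytope
$$\Big\{t \in \prod_{i=1}^n [0,k_i] ~\Big|~ a + \sum_{i=1}^n t_iu_i = z\Big\}.$$
The vectors $u_i$ with $0 < t_i < k_i$ are linearly independent. After renumbering, we may thus assume that $u_1, \dots, u_d$ are linearly independent and that $t_i \in \{0,k_i\}$ for $i > d$.

For each $i \le d$, the number $t_i$ lies in an interval of length $2$ in $[0,k_i]$ with integer endpoints. Let $b_i$ be an endpoint nearest to $t_i$, and write the other endpoint as $b_i + 2\varepsilon_i$, with $\varepsilon_i = \pm1$. Put $b_i = t_i$ for $i > d$, and let $b = a + \sum_{i=1}^n b_iu_i \in \ZZ^d$. Then
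$$z \in b + \sum_{i=1}^d [0,\varepsilon_iu_i] \qquad \text{and} \qquad b + \sum_{i=1}^d [0,2\varepsilon_iu_i] \subseteq Z.$$
Apply Proposition \ref{prop.cube} to $z - b$, in the coordinates given by $\varepsilon_1u_1, \dots, \varepsilon_du_d$. It shows that $z$ lies in a unimodular simplex contained in $Z$.
\end{proof}

\begin{corollary} \label{cor.union}
Let $P \subseteq \RR^d$ be a lattice $d$-polytope that is a union of lattice zonotopes, of any dimensions. Then $kP$ has a unimodular cover for every integer $k \ge 2$.
\end{corollary}

\begin{proof}
There are finitely many lattice zonotopes in $P$. Those of dimension $d$ therefore cover a closed dense subset of $P$, and hence all of $P$. Apply Theorem \ref{thm.zonotope} to their $k$-th dilates.
\end{proof}

\section{Minkowski sums and Newton polyhedra} \label{sec.Minkowski}

In this section, we apply Theorem \ref{thm.zonotope} to sums of arbitrary lattice polytopes. By a \emph{doubled zonotope} we mean a set of the form $a + \sum_{i=1}^n [0,2u_i]$ with $a, u_i \in \ZZ^d$ and $n \ge 0$. A Minkowski sum of doubled zonotopes is again a doubled zonotope.

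The next lemma is a geometric form of Walker's alias method \cite{Wal1977}.

\begin{lemma} \label{lem.alias}
Let $P \subseteq \RR^d$ be a lattice polytope of dimension at most $r$, and let $k \ge 2r$ be an integer. Then $kP$ is a union of doubled zonotopes.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r = 0$ being clear. Let $r \ge 1$ and $z \in kP$. By Carath\'eodory's theorem, $z = \sum_{i=0}^r t_ip_i$, where the $p_i$ are vertices of $P$, $t_i \ge 0$ and $\sum_i t_i = k$. If $k > 2r$, then some $t_i \ge 1$, and it suffices to treat $z - p_i \in (k-1)P$. So we may assume that $k = 2r$.

Number the points so that $t_0$ is the smallest coefficient and $t_1$ is the largest. Then $t_0 < 2$ and $t_1 \ge (2r-t_0)/r \ge 2 - t_0$. Hence
$$z = \big(t_0p_0 + (2-t_0)p_1\big) + z' \qquad \text{with} \qquad z' \in (2r-2)\conv(p_1, \dots, p_r).$$
The first term lies in the segment $[2p_0,2p_1] \subseteq 2P$, which is a doubled zonotope. By induction, $z'$ lies in a doubled zonotope contained in $(2r-2)P$. The sum of these two zonotopes contains $z$ and is contained in $2rP$.
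\end{proof}

\begin{theorem} \label{thm.Minkowski}
Let $P_1, \dots, P_s \subseteq \RR^d$ be lattice polytopes whose sum has dimension $d$, and let $k_i \ge 2\dim P_i$ be integers. Then $k_1P_1 + \dots + k_sP_s$ has a unimodular cover.
\end{theorem}

\begin{proof}
By Lemma \ref{lem.alias}, each $k_iP_i$ is a union of doubled zonotopes, and hence so is their sum. As in Corollary \ref{cor.union}, those of dimension $d$ already cover the sum. Each of them has a unimodular cover by Theorem \ref{thm.zonotope}.
\end{proof}

\begin{example}
Let $P$ be a Minkowski sum of lattice polygons. Then $kP$ has a unimodular cover for all $k \ge 4$, regardless of the dimension of $P$.
\end{example}

We end with an application to monomial ideals. Let $I$ be a nonzero proper monomial ideal in a polynomial ring in $d$ variables over a field. Its \emph{Newton polyhedron} $\NP(I)$ is the convex hull of the exponents of the monomials in $I$. The lattice points of $\NP(I)$ are the exponents of the monomials in the integral closure $\overline I$ (see \cite[Section 1.4]{HS2006}). The analytic spread $\ell(I)$ is one more than the largest dimension of a compact face of $\NP(I)$; see \cite[Theorem 2.3]{BA2003} and \cite[Corollary 4.10]{Sin2007}.

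The proof below passes to a compact face in order to replace $d$ by the analytic spread. This device was used by Singla \cite[Theorem 5.1]{Sin2007} and by H\`a and Nguy$\tilde{\text{\^e}}$n \cite[Section 6]{HN2021}.

\begin{corollary} \label{cor.monomial}
Let $I_1, \dots, I_s$ be nonzero proper monomial ideals in $d$ variables, and let $I = I_1^{k_1} \cdots I_s^{k_s}$, where the $k_i$ are positive integers with $k_i \ge 2(\ell(I_i)-1)$. Then $\NP(I)$ is a union of unimodular simplices. In particular, for every $n \ge 1$, each monomial in $\overline{I^n}$ is a product of $n$ monomials in $\overline I$, at most $d+1$ of which are distinct.
\end{corollary}

\begin{proof}
Let $q \in \NP(I_i)$. Among the points $p \in \NP(I_i)$ with $p \le q$ coordinatewise, choose one with the least coordinate sum. Let $F$ be the face containing $p$ in its relative interior. If $F$ were unbounded, it would have a nonzero recession vector $w \ge 0$. Then $p - \varepsilon w \in F$ for small $\varepsilon > 0$, contradicting the choice of $p$. Thus $F$ is a lattice polytope of dimension at most $\ell(I_i)-1$, and $q \in F + \RR^d_{\ge 0}$.

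Since $\NP(I) = \sum_i k_i\NP(I_i)$, it follows that $\NP(I)$ is the union of the sets
$$k_1F_1 + \dots + k_sF_s + a + [0,2]^d,$$
where $F_i$ is a compact face of $\NP(I_i)$ and $a \in \ZZ^d_{\ge 0}$. By Lemma \ref{lem.alias}, each of these sets is a union of $d$-dimensional doubled zonotopes. Theorem \ref{thm.zonotope} gives the first assertion.

Now let $b$ be the exponent of a monomial in $\overline{I^n}$. Then $b/n$ lies in a unimodular simplex $\conv(p_0, \dots, p_d) \subseteq \NP(I)$. The vectors $(p_i,1)$ form a basis of $\ZZ^{d+1}$, so $(b,n)$ is a nonnegative integer combination of them. This proves the second assertion.
\end{proof}

\begin{thebibliography}{Wal77}

\bibitem[BA03]{BA2003} C.~Bivi\`a-Ausina, \emph{The analytic spread of monomial ideals}, Comm. Algebra \textbf{31} (2003), 3487--3496.

\bibitem[Bro61]{Bro1961} J.~L.~Brown, Jr., \emph{Note on complete sequences of integers}, Amer. Math. Monthly \textbf{68} (1961), 557--560.

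\bibitem[BG99]{BG1999} W.~Bruns and J.~Gubeladze, \emph{Normality and covering properties of affine semigroups}, J. Reine Angew. Math. \textbf{510} (1999), 161--178.

\bibitem[BG02]{BG2002} W.~Bruns and J.~Gubeladze, \emph{Unimodular covers of multiples of polytopes}, Doc. Math. \textbf{7} (2002), 463--480.

\bibitem[BG09]{BG2009} W.~Bruns and J.~Gubeladze, \emph{Polytopes, rings, and $K$-theory}, Springer Monographs in Mathematics, Springer, 2009.

\bibitem[CS23]{CS2023} G.~Codenotti and F.~Santos, \emph{Unimodular covers of $3$-dimensional parallelepipeds and Cayley sums}, Comb. Theory \textbf{3} (2023), no.~3, Paper No.~2.

\bibitem[HN21]{HN2021} H.~T.~H\`a and T.~T.~Nguy$\tilde{\text{\^e}}$n, \emph{Newton-Okounkov body, Rees algebra and analytic spread of graded families of monomial ideals}, arXiv preprint, 2021.

\bibitem[HS06]{HS2006} C.~Huneke and I.~Swanson, \emph{Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture Note Series 336, Cambridge University Press, 2006.

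\bibitem[OW26]{OW2026} T.~Oertel and N.~Wengiel, \emph{Linear bounds for unimodular covers}, arXiv:2612.29222, 2026.

\bibitem[Seb90]{Seb1990} A.~Seb\H{o}, \emph{Hilbert bases, Carath\'eodory's theorem and combinatorial optimization}, in: Integer Programming and Combinatorial Optimization, University of Waterloo Press, 1990, 431--455.

\bibitem[She74]{She1974} G.~C.~Shephard, \emph{Combinatorial properties of associated zonotopes}, Canad. J. Math. \textbf{26} (1974), 302--321.

\bibitem[Sin07]{Sin2007} P.~Singla, \emph{Minimal monomial reductions and the reduced fiber ring of an extremal ideal}, Illinois J. Math. \textbf{51} (2007), 1085--1102.

\bibitem[vT07]{vT2007} M.~von Thaden, \emph{Unimodular covers and triangulations of lattice polytopes}, Ph.D. thesis, Universit\"at Osnabr\"uck, 2007.

\bibitem[Wal77]{Wal1977} A.~J.~Walker, \emph{An efficient method for generating discrete random variables with general distributions}, ACM Trans. Math. Software \textbf{3} (1977), 253--256.

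\end{thebibliography}

\end{document}
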